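# Quantum limits on compact hyperbolic surfaces are more than half Liouville

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that every quantum limit on a compact hyperbolic surface dominates $\frac12+c$ times the Liouville measure, where $c>0$ is an absolute constant. No arithmetic assumption is made and no eigenfunctions are excluded. The weight exceeds one half, at which the analogous statement for quantum cat maps stops. The main tool is an uncertainty principle beyond the Ehrenfest time, proved by comparing the information carried by nested frequency bands. Two applications are given.

**Keywords:** Horocycle flow; Quantum unique ergodicity; Relative entropy; Semiclassical measures; Uncertainty principle.

## 1. Introduction

Let $M$ be a closed connected hyperbolic surface, and let $\varphi_j$ be normalized Laplace eigenfunctions with eigenvalues $\frac14+\lambda_j^2\to\infty$. A weak limit $\mu$ of their microlocal lifts is called a quantum limit. It is a probability measure on $S^*M$ that is invariant under the geodesic flow. The Liouville measure $m$ is ergodic, so
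$$\mu=\alpha_\mu m+(1-\alpha_\mu)\mu_{\rm sing},\qquad \mu_{\rm sing}\perp m. \tag{1.1}$$
Rudnick and Sarnak (1994) conjectured that $\alpha_\mu=1$. Shnirelman (1974), Colin de Verdière (1985) and Zelditch (1987) proved this along a subsequence of density one, and Lindenstrauss (2006) proved it for Hecke eigenfunctions on arithmetic surfaces.

For arbitrary sequences, two kinds of restriction are known. The first concerns entropy. Anantharaman (2008) showed that $\mu$ has positive entropy, and Anantharaman and Nonnenmacher (2007) obtained the lower bound $\frac12$. Cohen and Dyatlov (2026) proved a nonlinear uncertainty principle as part of announced work on this entropy. The second concerns the support. Dyatlov and Jin (2018) showed that $\mu$ charges every open set, using the fractal uncertainty principle of Bourgain and Dyatlov (2018). Nonnenmacher (2026) surveys these results.

Neither restriction excludes a purely singular $\mu$. Anantharaman and Silberman (2013) found a Haar component on certain spaces of higher rank, but to our knowledge the inequality $\alpha_\mu>0$ has remained open for surfaces. There is also an obstacle at one half. Faure, Nonnenmacher and De Bièvre (2003) constructed eigenstates of quantum cat maps whose limit is half Lebesgue and half carried by a periodic orbit; see also Faure and Nonnenmacher (2004). An argument that also applies to these maps cannot give more than $\alpha_\mu\ge\frac12$.

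This paper proves that $\alpha_\mu\ge\frac12+c$. The constant $c$ is absolute but small, and the full conjecture remains open. We pass one half by using the shearing of nearby horocycles, which underlies the rigidity theory of Ratner (1983) and has no counterpart for cat maps. If a function is concentrated on thin sets in both position and frequency, then the state of a frequency band allows this shear to be measured. A band has too few dimensions to store all of that information, and an uncertainty principle follows. The measurement is built from the recovery maps of Petz (1986). Suitable scales are found by an entropy pigeonhole argument, in the spirit of Tao (2016).

Section 2 defines the band entropy and bounds it. Section 3 gives the uncertainty principle and the main theorem, and Section 4 gives the applications. The Appendix contains the proofs.

## 2. Band entropy and its upper bound

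### 2.1. Thin sets and band entropy

After passing to a double cover, we may assume that $S^*M=Z=\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$. Put
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n(\xi)=\begin{pmatrix}1&0\\\xi&1\end{pmatrix},\quad a(t)=\begin{pmatrix}2^{-t/2}&0\\0&2^{t/2}\end{pmatrix}.$$
Then $n(x)a(t)=a(t)n(2^tx)$ and $\bar n(\xi)a(t)=a(t)\bar n(2^{-t}\xi)$. Entropies are measured in bits. We write $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(-x\xi)\,dx$, and $g(D)$ is the Fourier multiplier with symbol $g$.

Fix $\varepsilon\in(0,1)$ and a power of two $L\ge1/\varepsilon$. A subset of $\mathbb R$ is *thin at scale $r$* if its $r/L$-neighbourhood fills at most a fraction $\varepsilon$ of every interval of length $r$. For a unit vector $f\in L^2(\mathbb R)$, let $d(f,r)$ be the infimum of $\int_{S^c}|f|^2$ over such sets $S$.

A *random grid* is a nested dyadic grid with a uniformly distributed shift, and entropies are conditioned on this shift. Let $\nu$ be a probability density and $t<t'$ integers. The *band entropy* is
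$$h(\nu;t,t')=H(J\mid J'),$$
where $J\subset J'$ are the cells of lengths $2^t$ and $2^{t'}$ that contain a sample from $\nu$. A *random piece of $f$ of mesh $\delta$* is $f_I=1_If/\|1_If\|$, where the cell $I$ of length $\delta$ in a random grid is chosen with probability $\|1_If\|^2$.

### 2.2. The upper bound

**Theorem 2.1.** *Suppose that a closed set $U\subset Z$ has a neighbourhood $U'$ such that $\{\xi:z\bar n(\xi)\in U'\}$ is thin at scale $1$ for every $z\in Z$. For every sufficiently large $W$ there are $\delta$ and $s_0$ with the following property. For all $s\ge s_0$, $z\in Z$ and unit $f$, a random piece of mesh $\delta$ satisfies*
$$E\,h(|\hat f_I|^2;s,2s)\le C_0\,s\Big(\varepsilon+\frac1s\sum_{q=1}^s d(f,L^22^{-q})+\frac1W\sum_{p=1}^W u_p\Big),$$
*where $u_p=\int 1\{z\bar n(\xi)a(-p)\notin U\}\,|\hat f(\xi)|^2d\xi$ and $C_0$ is an absolute constant.*

The hypothesis on the frequencies involves only scales below $1$, while the conclusion concerns the scales between $2^s$ and $2^{2s}$.

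## 3. The Liouville component

Applying Theorem 2.1 once to $f$ and once to $\hat f$ gives the following uncertainty principle.

**Theorem 3.1.** *There is an absolute constant $\eta_0>0$ with the following property. Let $\sigma:Z\to[0,1]$ be continuous with $m(\operatorname{supp}\sigma)<\eta_0$. If $W$ is sufficiently large and $s\ge s_0(\sigma,W)$, then for all $z_1,z_2\in Z$,*
$$\frac1W\sum_{p=1}^W\sigma\big(z_1\bar n(D)a(-p)\big)+\frac1s\sum_{q=1}^s\sigma\big(z_2n(x)a(q)\big)\le2-\eta_0$$
*as operators on $L^2(\mathbb R)$.*

For an eigenfunction, these two sums observe the geodesic flow at times more than $\log\lambda$ apart. It follows that $\mu_{\rm sing}$ cannot be visited at two times $\log\lambda$ apart. It also follows that visits cannot alternate without gaps, as they do for cat maps. This leads to our main result.

**Theorem 3.2.** *There is an absolute constant $c>0$ such that every quantum limit on every closed connected hyperbolic surface satisfies $\mu\ge(\frac12+c)\,m$.*

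## 4. Applications

### 4.1. Mass in open sets

Theorem 3.2 and weak compactness give, for every open $\Omega\subset M$ and every sequence of eigenfunctions,
$$\liminf_{j\to\infty}\int_\Omega|\varphi_j|^2\ge\Big(\frac12+c\Big)\frac{\operatorname{area}(\Omega)}{\operatorname{area}(M)}.$$
Dyatlov and Jin (2018) obtained a positive lower bound depending on $\Omega$. The bound here is within a factor of two of the conjectured value.

### 4.2. Scars and entropy

Every Liouville-null set, in particular the union of all closed geodesics, has $\mu$-mass at most $\frac12-c$. The half-scarred limits of cat maps therefore have no analogue on $M$. Since entropy is affine, $\mu$ also has at least $\frac12+c$ times the entropy of $m$.

## Appendix: Technical lemmas and proofs

A *pinching* $\mathcal D$ deletes the off-diagonal blocks of an operator. If there are $n$ blocks, then $\rho\le n\mathcal D\rho$ for every state $\rho$, and the relative entropy $\mathrm{Ent}(\rho\|\mathcal D\rho)$ lies in $[0,\log n]$. This quantity is convex and decreases under channels that commute with $\mathcal D$. It is the conditional entropy of the block label given a purifying system. Hence it is continuous in trace norm, with a modulus depending only on $n$ (Alicki and Fannes, 2004).

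We also use two standard facts.

* **(F1)** If $S$ fills at most a fraction $\varepsilon$ of every interval of length $r$, and $\Lambda$ is an interval of length $O(1/r)$, then $\|1_S(x)1_\Lambda(D)\|^2=O(\varepsilon)$.
* **(F2)** Cutting a function by a random grid of mesh $r$ convolves the law of the dual variable with a Fejér kernel. This kernel has mass $O(1/(rt))$ outside $[-t,t]$.

The first lemma follows the method of Carlen and Vershynina (2020); see also Gao and Wilde (2021).

**Lemma A.1.** *Let $\rho$ be a faithful state in finite dimension and $\mathcal D$ a pinching with $n$ blocks. Let $\mathcal E$ be a trace-preserving conditional expectation commuting with $\mathcal D$. Put $K=(\mathcal E\rho)^{1/2}(\mathcal{DE}\rho)^{-1/2}$ and*
$$\gamma=\mathrm{Ent}(\rho\|\mathcal D\rho)-\mathrm{Ent}(\mathcal E\rho\|\mathcal{DE}\rho).$$
*Then $\mathcal D(K^*K)=1$ and $\|K(\mathcal D\rho)^{1/2}-\rho^{1/2}\|_2\le C_n\gamma^{1/4}$.*

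*Proof.* The first claim is immediate. Put $\tau=\mathcal D\rho$, $\tau_0=\mathcal E\tau$ and $\Delta X=\rho X\tau^{-1}$. Define $\Delta_0$ in the same way from $\mathcal E\rho$ and $\tau_0$, on the range of $\mathcal E$. The map $V(X\tau_0^{1/2})=X\tau^{1/2}$ is a Hilbert–Schmidt isometry with $V^*\Delta V=\Delta_0$. Set
$$w_t=(t+\Delta)^{-1}\tau^{1/2}-V(t+\Delta_0)^{-1}\tau_0^{1/2}.$$
The resolvent formulas for $x\ln x$ and $\sqrt x$ give
$$\gamma\ln2=\int_0^\infty t\langle w_t,(t+\Delta)w_t\rangle\,dt\ge\int_0^\infty t^2\|w_t\|^2dt,$$
$$\|K\tau^{1/2}-\rho^{1/2}\|_2\le\frac1\pi\int_0^\infty t^{1/2}\|w_t\|\,dt.$$
Since $\rho\le n\tau$, we have $\|w_t\|\le\min(2/t,\,2\sqrt n/t^2)$. Use this bound outside $[\gamma^{1/2},\gamma^{-1/2}]$ and Cauchy–Schwarz inside. $\Box$

The conclusions drawn below from Lemma A.1 involve only square roots and uniformly bounded operators. They extend to our infinite-dimensional states by faithful finite-dimensional approximation.

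**Lemma A.2.** *If $\ell=t'-t$ is large, every unit $g$ satisfies*
$$h(|g|^2;-t',-t)+h(|\hat g|^2;t,t')\ge\ell/100.$$

*Proof.* Suppose not, and fix grids for which the sum is smaller. Let $X$ and $Y$ be the unions of the small cells of conditional probability at least $2^{-\ell/10}$, for $|g|^2$ and $|\hat g|^2$ respectively. Each has mass at least $0.9$, so $\|1_X(x)1_Y(D)\|\ge0.8$.

Majorize $1_X$ by a sum of nonnegative Schwartz bumps with spectrum in $[-2^{t'},2^{t'}]$. Majorize $1_Y$ likewise, with spectrum in $[-2^{-t},2^{-t}]$. Group the bumps by large cells into $\chi_I$ and $\psi_J$. Each $\chi_I(x)\psi_J(D)$ has Hilbert–Schmidt norm $O(2^{-0.4\ell})$. The Cotlar–Stein products of these operators decay rapidly in the distance between the indices, uniformly in $\ell$. Their sum therefore has norm $o(1)$, a contradiction. $\Box$

### Proof of Theorem 2.1

We choose $\ell,N,1/\delta_1,w,b,W,q_0,s$ in this order, each large in terms of its predecessors and of $\varepsilon,L,U,M$. The number $\delta_1$ is a power of two. A quantity is *negligible* if the choices from $w$ onward make it arbitrarily small. Throughout, $q_0\le q\le s$. Auxiliary random objects are mutually independent and known to all operations, and estimates are averaged over them.

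**Step 1: band states.** Take a random grid in $x$, put $\delta=2^{-w}\delta_1$, and let $\mathcal Jg=(\widehat{1_Ig})_I$, where $I$ runs over the cells of length $\delta$. This is an isometry into $L^2(\mathbb R;\ell^2)$. Put $F=\mathcal Jf$. For $-w<p\le W$, call the cells of length $2^pL^2$ *coarse* and those of length $2^p\delta_1$ *fine*.

Choose a band $J=[\xi_0,\xi_0+2^q]$ with density $2^{-q}\|1_JF\|^2d\xi_0$, and put $g_J=z\bar n(\xi_0)a(q)$. Take an independent sequence of $m$-distributed points. The *root* $g^\flat$ is the first of them for which
$$g_J=g^\flat n(v)a(\tau)\bar n(r),\qquad |v|,|\tau|\le2^{-q/2},\quad 0\le r\le1.$$
There are no closed horocycles, so these coordinates are unique for large $q$. This is the consistent sampling of Kleinberg and Tardos (2002): points at distance $t$ have the same root except with probability $O(2^{q/2}t)$.

Call $\xi^*=\xi_0-2^qr$ the *centre* of $J$. For $\xi\in J$ we have
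$$z\bar n(\xi)a(q)=g^\flat n(v)a(\tau)\bar n(y),\qquad y=2^{-q}(\xi-\xi^*)\in[0,2].$$
Translate $1_JF$ so that the centre is at $0$, and measure its coarse cell.

Let $\theta$ record the root, the coarse cell, and $(v,\tau)$ rounded on a random grid of mesh $2^{-q-p-w}$. Let $\theta_0$ be the same record with mesh $\varrho2^{-q-p}$, where $\varrho$ is a small dyadic multiple of $L^{-2}$. Let $\rho_\theta$ be the density operator of the translated vector conditional on $\theta$.

Let $\mathcal D$ be the pinching by fine cells $j$, which have positions $x_j$. Let $\mathcal D'$ be the pinching by sub-bands $k$, which are the cells of a random grid of mesh $2^{-b}$ in $y$ and have positions $y_k$. These pinchings commute. Put
$$A_\theta=\mathcal D\rho_\theta,\qquad B_\theta=\mathcal D'\rho_\theta,\qquad c_\theta=\mathcal{DD}'\rho_\theta .$$
We write $\|X_\theta\|^2=E\operatorname{tr}X_\theta^*X_\theta$. Norms of errors are also averaged over $1\le p\le W$ and $q_0\le q\le s$.

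Given $\theta_0$, the remaining information in $\theta$ is
$$\kappa=(\kappa_1,\kappa_2)=2^{q+p}\big((\tau-\tau_0)\ln2,\ -2^{\tau_0}(v-v_0)\big)=O(\varrho),$$
where $(v,\tau)$ and $(v_0,\tau_0)$ are the two rounded values. Matrix multiplication gives
$$n(v)a(\tau)\bar n(y)=n(v_0)a(\tau_0)\bar n(y')g',\qquad 2^q(y'-y)=2^{-p}(\kappa_1y+\kappa_2y^2)+O(2^{-q-2p}), \tag{A.1}$$
where $g'$ is upper triangular and within $O(2^{-q-p})$ of the identity. Put $t_k=2^{-p}(\kappa_1y_k+\kappa_2y_k^2)$.

**Step 2: two recovery operators.** We construct operators $R$ and $Q$ that depend only on $\theta_0$.

Put $\Phi(p)=E\,\mathrm{Ent}(A_\theta\|c_\theta)\in[0,b+3]$. Replacing $\theta$ by $\theta_0$ leaves a value of at least $\Phi(p-w)$, because level $p-w$ has a coarser record and a finer pinching. The loss is therefore at most $\Phi(p)-\Phi(p-w)$, whose average over $p$ is at most $w(b+3)/W$. Apply Lemma A.1 to $A_\theta$ and $\mathcal D'$, with $\mathcal E$ forgetting $\theta$ given $\theta_0$. This gives $R$, diagonal in $j$, such that
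$$\mathcal D'(R^*R)\le1,\qquad \|Rc_\theta^{1/2}-A_\theta^{1/2}\|\ \text{ is negligible}. \tag{A.2}$$

Next put $\Psi(q)=E\,\mathrm{Ent}(\rho_\theta\|A_\theta)\in[0,\log(L^2/\delta_1)]$. Except for the two sub-bands cut by the ends of $J$, a sub-band is distributed as a band of level $q-b$. By (A.1), $\theta_0$ and $k$ predict its record at that level correctly, except with probability $O(2^{w-b})$ plus a negligible term. Its true centre differs from the predicted centre by $-t_k+O(2^{-p-w}+2^{-p-b})$.

Measure $k$, translate by the predicted centre corrected by $t_k$, and retain only the predicted record. The vectors are localized in $x$ to a coarse cell, up to negligible tails by (F2). The resulting ensemble is thus negligibly close in trace norm to the ensemble of level $q-b$.

Consequently, the two operations "apply $\mathcal D'$" and "translate and forget" together lose at most $\Psi(q)-\Psi(q-b)$ of relative entropy, plus a negligible term. The average of this difference over $q$ is negligible. Lemma A.1 and its adjoint, applied to the first operation, show that
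$$\|B_\theta^{1/2}c_\theta^{-1/2}A_\theta^{1/2}-\rho_\theta^{1/2}\|\quad\text{and}\quad\|A_\theta^{1/2}c_\theta^{-1/2}B_\theta^{1/2}-\rho_\theta^{1/2}\|\quad\text{are negligible}. \tag{A.3}$$

Apply Lemma A.1 to the second operation, and undo the predicted translations. On vectors in the fine cell $j$, translation by $t_k$ equals the scalar $u_\theta(j,k)=e(\pm x_jt_k)$, with a fixed sign. The mean square error is $O(\delta_1^2)$ plus a negligible term. We obtain $Q$, diagonal in $k$, such that $Q_\theta=u_\theta^*Qu_\theta$ satisfies
$$\mathcal D(Q^*Q)\le1,\qquad \|Q_\theta c_\theta^{1/2}-B_\theta^{1/2}\|\le O(\delta_1)+\text{negligible}. \tag{A.4}$$

If $X$ is diagonal in $j$, then $\|XB_\theta^{1/2}\|=\|Xc_\theta^{1/2}\|$. Taking $X=R-A_\theta^{1/2}c_\theta^{-1/2}$, we see from (A.2) and (A.3) that $RB_\theta^{1/2}$ approximates $\rho_\theta^{1/2}$. Moreover, $R$ does not increase the norm of operators diagonal in $k$. The same statements hold with the roles of $j$ and $k$ exchanged. Hence
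$$\|RQ_\theta c_\theta^{1/2}-\rho_\theta^{1/2}\|+\|Q_\theta Rc_\theta^{1/2}-\rho_\theta^{1/2}\|\le O(\delta_1)+\text{negligible}. \tag{A.5}$$

**Step 3: non-concentration.** Put $d=\varepsilon+d(f,L^22^{-q})+u_p$. Let $\rho_\theta=\sum_h\rho_{\theta,h}$ be any decomposition into positive operators. For each $h$, let $\Lambda_h$ consist either of the labels $j$ within $2^p$ of some point, or of the labels $k$ within $L^{-2}$ of some point. We claim that
$$E\sum_h\operatorname{tr}(1_{\Lambda_h}\rho_{\theta,h})=O(d). \tag{A.6}$$
It suffices to find, for each type of label, a projection $P$ with $E\operatorname{tr}\rho_\theta(1-P)=O(d)$ and $\|P1_{\Lambda_h}\|^2=O(\varepsilon)$.

For the labels $k$, take a nearly optimal set in the definition of $d(f,L^22^{-q})$. Let $P$ restrict every component, in the variable $x$, to the $L2^{-q}$-neighbourhood of this set. The two properties follow from (F2) and (F1).

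For the labels $j$, let $Y$ be the set of frequencies at which the value of $z\bar n(\xi)a(-p)$ predicted by $\theta$ lies in $U'$. This set is thin at scale $2^{-p}$. Near $J$, it contains every frequency at which the true value lies in $U$. Take $P=\mathcal J1_{Y^+}(D)\mathcal J^*$, where $Y^+$ is the $2^{-p}/L$-neighbourhood of $Y$. By (F2), the cutoff $1_J$ commutes with $\mathcal J$ up to a negligible mean square error. Thus (F2) and (F1) apply again.

**Step 4: measuring the shear.** We show that a measurement of $c_\theta$, depending only on $\theta_0$, estimates $\kappa$ to any accuracy fixed before $N$. Its average failure probability is $O(d)$.

For cells $\alpha=(j,k)$ and $\beta=(j',k')$, let $M_1(\beta,\alpha)$ and $M_2(\beta,\alpha)$ be the blocks of $RQ$ and $QR$. By (A.2) and (A.4), $\sum_\beta M_i^*M_i\le1$ for each $\alpha$. Therefore
$$\tfrac12\big(M_1(\beta,\alpha)\pm iM_2(\beta,\alpha)\big)$$
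are Kraus operators of an instrument with outcomes $(\beta,\pm)$, completed if necessary by a failure outcome. It moves the system from cell $\alpha$ to cell $\beta$, and it depends only on $\theta_0$.

Each block of $RQ$ passes through the single cell $(j',k)$, and each block of $QR$ passes through $(j,k')$. So (A.5) says that $M_1c_\theta^{1/2}$ and $M_2c_\theta^{1/2}$ both approximate $\rho_\theta^{1/2}(\beta,\alpha)$, up to scalar phases. Apart from a fixed sign, the two phases differ by
$$\psi(\kappa)=2\pi2^{-p}(x_{j'}-x_j)(y_{k'}-y_k)\big(\kappa_1+\kappa_2(y_k+y_{k'})\big).$$
We choose $\varrho$ so that $|\psi|\le\pi/4$.

On $c_\theta$, our instrument is thus close to the following ideal one. The ideal instrument applies the Kraus operator $\rho_\theta^{1/2}(\beta,\alpha)c_\theta(\alpha)^{-1/2}$ and outputs an independent sign with mean $\sin\psi(\kappa)$. It preserves $c_\theta$ exactly, since
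$$\sum_\alpha\rho_\theta^{1/2}(\beta,\alpha)\rho_\theta^{1/2}(\beta,\alpha)^*=c_\theta(\beta).$$
Run the instrument $N$ times. Replacing one step at a time shows that the real and ideal outputs differ in total variation by $O(N)$ times the error in (A.5). This is at most $\varepsilon$ on average.

Call two consecutive steps *good* if each moves $x_j$ by at least $2^p$ and $y_k$ by at least $L^{-2}$, and the initial and final values of $y_k$ differ by at least $L^{-2}$. In the ideal process, the history up to a given step induces a decomposition of $\rho_\theta$ as in Step 3. By (A.6), each pair of steps is good with probability $1-O(d)$. Hence at least half of the pairs are good, except with probability $O(d)$.

For a good pair and any candidate $\kappa'$, one of the two steps satisfies
$$|\sin\psi(\kappa)-\sin\psi(\kappa')|\gtrsim L^{-4}|\kappa-\kappa'|.$$
Conditionally on the path, the signs are independent. By Hoeffding's inequality, least squares over a fine finite net then estimates $\kappa$ to the required accuracy, with probability $1-\varepsilon$, once $N$ is large.

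**Step 5: counting information.** Fix $p$. Partition $Z$ into cells of diameter about $\varrho'2^{-q-p}$, such that each ball of that radius meets $O(1)$ cells. Here $\varrho'$ is small in terms of $\varepsilon,L,M$. Let $\pi_q$ be the cell containing $g_J$. Let $V_q$ be the vector $1_JF$, translated by $\xi_0$, after measurement of $j$. Let $S_q=H(\pi_q,V_q\mid j)$ be the entropy of this classical–quantum state. By (F2), $S_q$ is bounded for bounded $q$, uniformly in $f$.

Divide a band of level $q+\ell$ into $2^\ell$ bands of level $q$, indexed by $i$. Pinching increases entropy, so
$$S_{q+\ell}\le S_q+\ell+H(\pi_{q+\ell}\mid\pi_q,i,j,V_q).$$
Given $\pi_q$ and $i$, there are $O(2^{3\ell})$ possible values of $\pi_{q+\ell}$. Only $O(1)$ values remain if the root is known and $(v,\tau)$ is known to within $\varrho'2^{-q-p-2\ell}$.

The cell $\pi_q$ determines $\theta_0$ except with probability $\varepsilon$, and it determines the centre to within $2^{-p}$. A translation of that size changes a state in a fine cell by $O(\delta_1)$ on average. Step 4 therefore supplies the required estimate of $(v,\tau)$. By data processing and Fano's inequality, the last conditional entropy is at most $O(1)+O(\ell d)$ on average. We choose $\ell$ so that the $O(1)$ term is at most $\varepsilon\ell$.

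Choose $p$ and a residue class of $q$ modulo $\ell$ for which these bounds are no worse than their averages. Summing, we find $s'\in(s-\ell,s]$ with
$$H(\pi_{s'}\mid j)\le S_{s'}\le s'+O(s\bar d), \tag{A.7}$$
where $\bar d$ is the bracket in the theorem.

It remains to bound the left side from below. Sample $\xi$ from the frequency law given $j$. Let $J\subset J'$ be the bands of levels $s'$ and $2s'$ containing it, with left ends $\xi_0$ and $\xi_1$. Partition $Z$ into cells comparable to Bowen balls of a small fixed radius for $a(t)$, $0\le t\le s'$. Let $\pi'$ be the cell of $g_J$. These cells have size about $2^{-s'}$ along $n$ and constant size along $a$ and $\bar n$. We use three observations.

* The cell $\pi_{s'}$ determines $\pi'$ up to $O(1)$ choices.
* Given $\xi$, the point $g_J$ is uniform on a unit $\bar n$-arc. Thus $H(\pi'\mid\xi,j)=O(1)$ and $H(\pi_{s'}\mid\xi,j)\ge s'-O(1)$.
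* Given $\xi_1$, the possible points $g_J$ are unit-spaced on an $\bar n$-arc of length $2^{s'}$. Each Bowen ball contains $O(1)$ of them.

Hence
$$H(\pi_{s'}\mid j)\ge H(\pi'\mid\xi_1,j)+H(\pi_{s'}\mid\pi',\xi,j)-O(1)\ge H(\xi_0\mid\xi_1,j)+s'-O(1).$$
Conditioning further on $I$ decreases $H(\xi_0\mid\xi_1,j)$, and replacing $s'$ by $s$ costs $O(\ell)$. Together with (A.7), this proves the theorem. $\Box$

### Proof of Theorem 3.1

Put $\varepsilon=\eta_0$, and suppose that the inequality fails on a unit vector $f$. Then each of the two averages has expectation greater than $1-\varepsilon$.

The horocycle flows are uniquely ergodic (Furstenberg, 1973). So, for suitable $t_0$ and all large $L$, the return sets of every horocycle to a small neighbourhood of $\operatorname{supp}\sigma$ are thin at scale $2^{t_0}$. Translating $\operatorname{supp}\sigma$ by the geodesic flow gives a set $U$ as in Theorem 2.1. This shifts the indices by a constant, which changes the averages by at most $\varepsilon$ when $W$ and $s$ are large. With $s_1=\lfloor s/2\rfloor$, that theorem gives
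$$E\,h(|\hat f_I|^2;s_1,2s_1)=O(\varepsilon s). \tag{A.8}$$

We now exchange position and frequency. By Markov's inequality, there is an integer $y\in[5s_1/3,2s_1]$ such that the terms $\sigma(z_2n(x)a(q))$ with $y<q\le y+W$ have average expectation $1-O(\varepsilon)$. Put $s_2=\lfloor s_1/3\rfloor$ and $g(u)=2^{y/2}\hat f_I(2^yu)$.

For any density, the cells of length $r/L$ whose conditional probability in their cell of length $r$ is at least $L^{-1/2}$ form a set thin at scale $r$, provided $L$ is large. The mass outside this set is at most $2/\log L$ times the corresponding conditional entropy. Thus (A.8) and the chain rule give
$$E\,\frac1{s_2}\sum_{q\le s_2}d(g,L^22^{-q})=O(\varepsilon).$$

Conjugation by the Weyl element sends $n(x)$ to $\bar n(-x)$ and $a(t)$ to $a(-t)$. Theorem 2.1 therefore applies to $g$. It yields random frequency pieces $f'$ of $f_I$ with
$$E\,h(|f'|^2;s_2-y,2s_2-y)=O(\varepsilon s).$$
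Since $[y-2s_2,y-s_2]\subset[s_1,2s_1]$ and conditioning decreases entropy, (A.8) also gives
$$E\,h(|\hat f'|^2;y-2s_2,y-s_2)=O(\varepsilon s).$$
The implied constants are absolute. For a small absolute $\eta_0$, these two bounds contradict Lemma A.2. $\Box$

### Proof of Theorem 3.2

Put $\beta=1-\alpha_\mu$. We may assume that $\beta\ge1/3$. There is an invariant Borel set $S$ with $m(S)=0$ and $\mu(S)=\beta$. Given a new small parameter $\varepsilon$, choose a smooth $\sigma:Z\to[0,1]$ with
$$m(\operatorname{supp}\sigma)<\eta_0,\qquad\|\sigma-1_S\|_{L^2(\mu)}\le\varepsilon.$$
Then $\|\sigma(\cdot\,a(t))-\sigma\|_{L^2(\mu)}\le2\varepsilon$ for every $t$. We next choose large integers $K$, $W$ and $s_0$, in this order, and finally let $\lambda\to\infty$ along the sequence defining $\mu$. Put
$$T=\log_2(\lambda/\pi),\qquad \Lambda=2\lfloor(T-2K)/40\rfloor,\qquad \eta=\min(\eta_0/100,\,1/2000).$$
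Implied constants below are absolute and may depend on $\eta$.

**Step 1: transfer to the line.** The eigenfunction generates a principal series representation. Hence there is an isometry $\iota:L^2(\mathbb R)\to L^2(Z)$ that intertwines right translation with
$$\pi(g)F(u)=|(g^{-1})'(u)|^{1/2+i\lambda}F(g^{-1}u).$$
Let $v_s$ be the unit Gaussian of width $2^{-s}$, and put $\nu_s=|\iota v_s|^2m$. Then
$$\int\Phi\,d\nu_s=\int\Phi(\zeta a(-s))\,d\nu_0(\zeta).$$

We have $\nu_{T/2}\to\mu$, by the argument of Wolpert (2001) and Lindenstrauss (2001), which we recall. Let
$$\varphi^{(n)}=\iota\Big[\pi^{-1/2}(1+u^2)^{-1/2-i\lambda}\Big(\frac{1+iu}{1-iu}\Big)^n\Big].$$
For rotation-finite $\Phi$, the microlocal lift is $\sum_k\int\Phi\,\varphi^{(k)}\overline{\varphi^{(0)}}$ (Zelditch, 1987). Integration by parts with the ladder operators gives
$$\int\Phi\,\varphi^{(n+k)}\overline{\varphi^{(n)}}=\int\Phi\,\varphi^{(k)}\overline{\varphi^{(0)}}+O_{\Phi,k}(|n|/\lambda).$$
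The coefficients $c_n$ of $v_{T/2}$ satisfy $\sum n^2|c_n|^2=O(\lambda)$ and $\sum_nc_{n+k}\bar c_n\to1$. The convergence follows.

For $0\le\Lambda'\le\Lambda$, let $\mathcal B=\mathcal B_1\times\mathcal B_2=[0,2^{K/2}]\times[0,2^{\Lambda'+K/2}]$ and $\Pi=1_{\mathcal B_1}(x)1_{\mathcal B_2}(D)$. Since $\Pi$ is Hilbert–Schmidt, the identity $\langle g,f_z\rangle=\iota(\Pi g)(z)$ defines $f_z\in L^2(\mathbb R)$, and $\int\|f_z\|^2dm=|\mathcal B|$. Choose $z$ with density $\|f_z\|^2/|\mathcal B|$, and put $f=f_z/\|f_z\|$.

For $0\le s\le\Lambda'$, sample $(x,\xi)$ with density $|\langle v_s^{x,\xi},f\rangle|^2$, where $v_s^{x,\xi}(u)=e(\xi(u-x))v_s(u-x)$. Two approximations describe this law. First,
$$\iint\|(\Pi-1_{\mathcal B}(x,\xi))v_s^{x,\xi}\|^2dx\,d\xi=O(2^{-K/4}|\mathcal B|).$$
Second, Taylor expansion gives $\|\pi(n(x)\bar n(2^{-T}\xi))v_s-v_s^{x,\xi}\|\to0$ uniformly on $\mathcal B$. So, up to a total variation error that is small for large $K$, the point $(x,\xi)$ is uniform in $\mathcal B$ and
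$$\zeta=zn(x)\bar n(2^{-T}\xi)\quad\text{has law }\nu_s. \tag{A.9}$$

Write $\sigma_t=\sigma(\zeta a(t))$. If $K-T+\Lambda'\le t\le-K$, then $\sigma_t$ differs from $\sigma(za(t))$ by $O_\sigma(2^{-K/2})$. Compare (A.9) for $s=0$ and $s=\Lambda'$, and repeat at most $21$ times. This shows that, under $\nu_0$, the law of $(\sigma_t,\sigma_{t'})$ is *stationary* in the window $[K-T,-K]$, up to an error $\varepsilon^2$ on Lipschitz test functions. For bounded $t'-t$, shifting to $-T/2$ identifies this law with the corresponding law under $\mu$.

Now take $\Lambda'=\Lambda$. For integers $0\le i\le\Lambda$, put
$$X_i=\sigma\big(zn(x)a(i-K)\big),\qquad Y_i=\sigma\big(za(-T)\bar n(D)a(i+K)\big),\qquad Z_i=1-X_i-Y_i.$$
We also regard $Y_i$ as a random variable, with $\xi$ drawn from $|\hat f|^2$. For large $K$, (A.9) and the semiclassical calculus (Zworski, 2012, Chapter 4) give the following facts.

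1. $\|[X_i,Y_{i'}]\|\le\varepsilon2^{i-i'}$ for $i\le i'$.
2. The variables $Y_i$ and $X_i$ have, up to $O(\varepsilon^2)$, the two-point laws of $\sigma_{i+K-T}$ and $\sigma_{i-K-\Lambda}$ under $\nu_0$, respectively. In particular, their first and second moments are $\beta+O(\varepsilon)$.
3. For bounded $i-i'$, the vectors $(X_i-X_{i'})f$ and $(1-X_i)X_{i'}f$ have mean square $O(\varepsilon^2)$. The same holds for $Y$.
4. $E\langle X_iY_if,f\rangle=\int\sigma_{-K}\sigma_{K-T}\,d\nu_0+O(\varepsilon)$.

Let bars denote averages over intervals of indices. After a dilation, Theorem 3.1 gives, for $s\ge s_0\gg K$,
$$(1-\bar Y_{(i-W,i]})+(1-\bar X_{(i,i+s]})\ge\eta_0/2. \tag{A.10}$$

**Step 2: the bound one half.** Let $g=X_{i-W}Y_{i+s_0}f$. By facts 1 and 3, both operators on the left of (A.10), with $s=s_0$, map $g$ to vectors of mean square $O(\varepsilon^2)$. Hence $E\|g\|^2=O(\varepsilon^2)$. The same facts give $E\|X_iY_if-g\|^2=O(\varepsilon^2)$. Therefore, for $W\le i\le\Lambda-s_0$,
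$$E\langle X_iY_if,f\rangle=O(\varepsilon),\qquad E\|Z_if\|^2=1-2\beta+O(\varepsilon). \tag{A.11}$$
Thus $\beta\le\frac12$. It remains to bound $1-2\beta$ from below.

By fact 4 and (A.11), $\int|\sigma_{-K}-\sigma_{K-T}|\,d\nu_0\ge2\beta-O(\varepsilon)\ge0.6$. Divide the window into $40$ steps of length $\Lambda/2$ and a bounded remainder. The triangle inequality and stationarity give
$$E\sum_{i\le\Lambda/2}Y_i(1-Y_{i+\Lambda/2})\ge\Lambda/300. \tag{A.12}$$

**Step 3: every transition has a cost.** For $i>W$ and $s\ge s_0$, put
$$G_{i,s}=1-\bar Y_{(i-W,i]}+\bar Y_{(i,i+s]}.$$
Let $a_t^{i,s}$ equal $1/W$ on $(i-W,i]$, $1/s$ on $(i,i+s]$, and $0$ elsewhere. We claim that every $g\in L^2(\mathbb R)$ satisfies
$$\|1\{G_{i,s}\le6\eta\}g\|^2\le C\sum_ta_t^{i,s}\|Z_tg\|^2+C\varepsilon^2\|g\|^2. \tag{A.13}$$

Let $G=G_{i,s}$, and obtain $G'$ from $G$ by replacing each $Y_t$ with $1-X_t$. In the product $e^{iuG}$, make these replacements one at a time, in increasing order of $t$. At each stage, commute the factor being replaced past the remaining $Y$ factors. By fact 1,
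$$\|(e^{iuG}-e^{iuG'})g\|\le|u|\sum_ta_t^{i,s}\|Z_tg\|+Cu^2\varepsilon\|g\|.$$
Take a smooth $0\le\phi\le1$ supported in $(-\eta,7\eta)$ and equal to $1$ on $[0,6\eta]$. Put $h=\phi(G)g$ and $h'=\phi(G')g$. By Fourier inversion, $\|h-h'\|^2$ is bounded by the right side of (A.13).

The first operator in (A.10) is at most $G$, and the second is at most $G'$. Testing (A.10) on $h$ therefore gives
$$(\eta_0/2-35\eta)\|h\|^2\le3\|h-h'\|^2,$$
which proves the claim.

**Step 4: there are many transitions.** Take a random grid in $\xi$. Let $\tilde Y_i$ be the value of $Y_i$ at the left end of the cell of length $2^i$ containing $\xi$, so that $|\tilde Y_i-Y_i|\le\varepsilon$.

Partition $(0,\Lambda]$ into blocks, working from right to left. Extend each block until the mean of $\tilde Y$ on it first exceeds $\eta$, and then start a new block. The leftmost block may be unfinished. Call a finished block *long* if its length is at least $4s_0$, and *short* otherwise.

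Split the sum in (A.12) according to the block containing $i+\Lambda/2$. If this block is unfinished, it also contains $i$, and these terms total at most $(\eta+\varepsilon)\Lambda$. For a short block $B$, let $Y^*$ be the value of $\tilde Y$ at a multiple of $s_0$ within $s_0$ of the right end of $B$. Then
$$\sum_B(1-\tilde Y_t)\le\eta^{-1}\sum_B\tilde Y_t(1-Y^*)+\sum_B|\tilde Y_t-Y^*|.$$
Each $t$ has only $O(1)$ possible reference points, so by fact 3 the short blocks contribute $O(\varepsilon\Lambda)$. Consequently,
$$E\sum_{B\text{ long}}|B|\ge\Lambda/400. \tag{A.14}$$

For $i>W$ and $s\in\{s_0,2s_0,4s_0,\dots\}$, let $\chi_{i,s}$ indicate that $i+s$ lies in a block whose right end is in $[i+2s,i+4s)$. This indicator depends only on the $\tilde Y_t$ with $t>i+s$.

The left half of a long block $B$ carries $\tilde Y$-mass at least $\eta|B|/4$. For each $i>W$ in that half, there is an $s$ with $\chi_{i,s}=1$, and the mean of $\tilde Y$ on $(i,i+s]$ is then at most $4\eta$. By fact 3, the indices with $1-\bar Y_{(i-W,i]}>\eta$ carry expected $\tilde Y$-mass $O(\varepsilon\Lambda)$. So (A.14) gives
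$$E\sum_{i,s}\|1\{G_{i,s}\le6\eta\}\chi_{i,s}(D)f\|^2\ge\Big(\frac{\eta}{1600}-O(\varepsilon)\Big)\Lambda. \tag{A.15}$$

To bound the same sum from above, put $N_t=\sum_{i,s}a_t^{i,s}\chi_{i,s}$. A block $B$ contributes $O(1)$ to $N_t$, and it contributes only if $t$ lies in its elevenfold enlargement. The blocks are disjoint, so the Hardy–Littlewood maximal inequality and duality give
$$\sum_tN_t^2=O(\Lambda).$$

Fix a large $N_0$. For each $t$, the vector-valued multiplier
$$\mathbf m_t=\big((a_t^{i,s})^{1/2}\chi_{i,s}1\{N_t\le N_0\}\big)_{i,s}$$
has norm at most $N_0^{1/2}$ and is constant on cells of length $2^t$. It commutes with $Y_t$. For large $K$, the function $X_t$ is uniformly close to one with spectrum in $[-2^{t-K/2},2^{t-K/2}]$. The commutator of that function with $\mathbf m_t$ sees only frequencies within $2^{t-K/2}$ of a cell boundary. Averaging over the grid gives $E\|[X_t,\mathbf m_t(D)]f\|^2\le\varepsilon N_0$.

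On the part where $N_t>N_0$, use $\|Z_t\|\le1$ and the bound on $\sum N_t^2$. Together with (A.11), this gives
$$E\sum_{i,s,t}a_t^{i,s}\|Z_t\chi_{i,s}(D)f\|^2\le C\Lambda\Big(N_0(1-2\beta+\varepsilon)+\frac1{N_0}\Big).$$
Also $E\sum_{i,s}\|\chi_{i,s}(D)f\|^2=O(\Lambda)$. Apply (A.13) to each $\chi_{i,s}(D)f$, sum, and compare with (A.15). Letting $\varepsilon\to0$ yields
$$\frac{\eta}{1600}\le C\Big(N_0(1-2\beta)+\frac1{N_0}\Big).$$
For a large absolute $N_0$, this gives $1-2\beta\ge2c$ with $c>0$ absolute. Hence $\alpha_\mu\ge\frac12+c$. $\Box$
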